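# Eigenvalue Bounds for Arbitrary Matrices via Zerofreeness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the columns of any square complex matrix can be multiplied by unit complex numbers so that its spectral radius is at most an absolute constant times its largest Euclidean row norm. Nothing is assumed about the dimension, operator norm, sparsity or short cycles of the matrix. The proof keeps the reversed characteristic polynomial zerofree in a disk while the multipliers move from the origin to the unit circle. We also obtain:

1. An eigenvalue analogue of the Kadison–Singer theorem for non-normal matrices: if $\sum_j |A_j|\preceq I$ and $\operatorname{tr}|A_j|\le\varepsilon$, then some unimodular combination of the $A_j$ has spectral radius $O(\sqrt\varepsilon)$.
2. For every directed graph with Perron eigenvalue $\lambda$, unimodular weights with spectral radius $O(\sqrt\lambda)$.
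3. A classification of the sets of multipliers that can replace the circle. A compact set not containing $0$ works exactly when it separates $0$ from $\infty$. In particular, real signs do not work.

## 1. Introduction

Write $\rho(A)$ for the spectral radius of a square matrix $A$, and define
$$V(A)_{jk}=|A_{jk}|^2,\qquad \sigma(A)=\sqrt{\rho(V(A))}.$$
The parameter $\sigma(A)$ is at most the largest Euclidean norm of a row of $A$, and at most that of a column.

Much of the theory of extreme eigenvalues consists of versions of one square-root law: randomizing $A$ brings its spectral radius down to about $\sigma(A)$. This is known for matrices with independent entries [AEK21, BCG22, HL25]. For nonbacktracking matrices it takes the form of the theorems of Friedman [Fri08] and of Bordenave, Lelarge and Massoulié [BLM15]. Mohanty and Rajaraman [MR25] showed that, up to constants, such laws follow from Jensen's formula and the second moment of $\det(I-zM)$.

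These results need hypotheses on the matrix, since in general a random choice creates outliers. For Hermitian matrices, Marcus, Spielman and Srivastava [MSS15a, MSS15b] showed that a *well-chosen* outcome avoids the outliers. This gave bipartite Ramanujan graphs of all degrees and solved the Kadison–Singer problem. Their argument depends on real-rootedness, and to our knowledge it has had no counterpart for the eigenvalues of non-normal matrices. Our main result is such a counterpart: the square-root law can be attained, up to a constant, for every matrix.

**Theorem 1.1.** *For every $A\in\mathbb C^{n\times n}$ there is a diagonal unitary matrix $D$ such that*
$$\rho(AD)\le 2000\,\sigma(A).$$

**Remark 1.2.** The bound is tight up to the constant, since $\rho(AD)=\sigma(A)=1$ whenever $A$ is unitary. If the rows of $A$ have norm at most $1$, Hadamard's inequality bounds the geometric mean of the moduli of the eigenvalues of $AD$ by $1$. Theorem 1.1 says that, for a suitable $D$, this bound holds up to a constant for every individual eigenvalue. Uniformly random phases can lose a factor of order $\sqrt{\log n}$ (Remark 3.1).

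We deduce Theorem 1.1 from a more general zerofreeness statement. Partition the indices of an $N\times N$ matrix into $n$ blocks. For $x\in\mathbb C^n$, let $D(x)$ be the diagonal matrix equal to $x_j$ on the $j$-th block. Let $\mathbb D$ be the open unit disk, and let $\mathbb E_\theta$ denote the average over $\theta\in[0,2\pi]$.

**Theorem 1.3.** *Let $F$ be an $N\times N$ matrix function, holomorphic near $\overline{\mathbb D}$, with $F(0)=0$ and blocks $F_{jk}$. Suppose that the $n\times n$ matrix*
$$V_{jk}=\mathbb E_\theta\,\|F_{jk}'(e^{i\theta})\|_{\rm HS}^2$$
*satisfies $\rho(V)\le 2000^{-2}$. Then for every open set $\Omega$ with $0\in\Omega\subseteq\mathbb D$, there is $d\in(\partial\Omega)^n$ such that*
$$\det\big(I-F(z)D(d)\big)\ne0\qquad\text{for all }|z|\le1 .$$

**Sums of non-normal matrices.** In Weaver's formulation [Wea04], the Kadison–Singer theorem [MSS15b] says the following. If positive semidefinite rank-one matrices sum to $I$ and have trace at most $\varepsilon$, then some signed sum of them has norm $O(\sqrt\varepsilon)$. We obtain an analogue for arbitrary summands. Write $|A|=(A^*A)^{1/2}$.

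**Corollary 1.4.** *Let $A_1,\dots,A_n\in\mathbb C^{m\times m}$ and $T_{jk}=\operatorname{tr}(|A_j|\,|A_k^*|)$. There are unit complex numbers $d_1,\dots,d_n$ with*
$$\rho\Big(\sum_j d_jA_j\Big)\le2000\sqrt{\rho(T)}.$$
*If $\sum_j|A_j|\preceq I$ and $\operatorname{tr}|A_j|\le\varepsilon$ for all $j$, then $\rho(T)\le\varepsilon$. If every $A_j$ has rank one, then $\rho(T)=\rho\big(\sum_jA_j\otimes\overline{A_j}\big)$.*

The hypothesis is one-sided, and no norm bound can hold under it. For $A_j=e_1e_j^{\top}$ we may take $\varepsilon=1$, yet every unimodular combination has norm $\sqrt n$.

**Directed graphs.** A $0/1$ matrix satisfies $V(A)=A$, so Theorem 1.1 gives the following.

**Corollary 1.5.** *Let $A$ be the adjacency matrix of any finite directed graph. There are unit complex numbers $d_v$ such that giving each edge $uv$ the weight $d_v$ produces a matrix of spectral radius at most $2000\sqrt{\rho(A)}$.*

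This applies, for example, to the nonbacktracking matrix of any irregular graph, with one phase for each directed edge. Applying [MSS15a] to the bipartite double of a digraph gives real edge signs and the bound $O(\sqrt\Delta)$, where $\Delta$ is the largest in- or out-degree. For irregular digraphs, $\Delta$ can be arbitrarily large compared with $\rho(A)$.

**Other multipliers.** The use of complex phases is forced. We determine exactly which multipliers suffice.

**Theorem 1.6.** *For a nonempty compact set $K\subset\mathbb C\setminus\{0\}$, the following are equivalent.*

- (a) *There is $C_K<\infty$ such that every square matrix $A$ admits a diagonal matrix $D$ with diagonal entries in $K$ and $\rho(AD)\le C_K\,\sigma(A)$.*
- (b) *The origin lies in a bounded component of $\mathbb C\setminus K$.*

*Moreover, for every $n$ there is a positive definite $n\times n$ matrix $A$, with rows of norm at most $2$, such that $\rho(AD)>n^{1/4}$ for every diagonal $\pm1$ matrix $D$.*

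Thus Theorem 1.1 is not a special case of any theorem that produces real signs, even when $A$ is symmetric.

**Random multipliers.** The method of [MR25] also extends to arbitrary $A$. It shows that the outliers produced by a random choice are controlled by the weighted cycles of $V(A)$. Eigenvalues are counted with multiplicity.

**Theorem 1.7.** *Let $\sigma(A)\le1$, and let $D$ be diagonal with independent entries satisfying $\mathbb E d_j=0$ and $\mathbb E|d_j|^2\le1$. For $s\in(0,1)$ and $\tau^2=e^s/s$,*
$$\mathbb E\prod_{\lambda\in\operatorname{spec}(AD):\,|\lambda|>\tau}\frac{|\lambda|^2}{\tau^2}\ \le\ \frac1{\det(I-sV(A))}.$$
*In particular, if $A$ is any $n\times n$ matrix with $|A_{jk}|\le n^{-1/2}$, then $\mathbb E\,\rho(AD)^2\le7$.*

**Method and earlier work.** We start at $x=0$ and repeatedly minimize a potential $R(x)$, which is the Perron root of a variance matrix built from the resolvent. A bound on $R$ keeps $\det(I-F(z)D(x))$ zerofree. The main step shows that $R$ has no interior local minimum, because it is strictly superharmonic at the given point along some complex line. Hence some coordinate of the minimizer reaches $\partial\Omega$, and we freeze it.

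Moving a fractional solution and freezing coordinates goes back to Beck and Fiala [BF81]. The closest work in spirit is the recent potential-function approach to Kadison–Singer of Ezeunala and Jiang [EJ26] and of Kathuria [Kat26]; see also [JSS26] for another algorithmic proof. Those results bound norms of Hermitian sums. Unimodular coefficients for vector balancing are studied in [GK26, KV26].

The spectrum of $AD$ is also a classical subject. Under conditions on principal minors, it can be stabilized or prescribed [FF58, Bal70, Fri75], but without control on the moduli of the entries of $D$. Rump [Rum03] studies the *maximum* of $\rho(AD)$ over diagonal unitaries.

Our constant is not optimized, and we do not claim an efficient algorithm. We bound eigenvalues and not norms, so our results do not contain the Kadison–Singer theorem itself.

**Organization.** Section 2 collects the analytic tools, and Section 3 proves Theorem 1.7. Section 4 proves a second-order estimate for Perron roots. Section 5 uses it to prove Theorem 1.3, Theorem 1.1 and Corollary 1.4. Section 6 proves Theorem 1.6. Sections 4–6 do not depend on Section 3.

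## 2. Complex analytic facts

We use Jensen's formula in the following form.

**Fact 2.1** ([MR25]). *For every square matrix $M$ and every $\tau>0$,*
$$\prod_{\lambda\in\operatorname{spec}(M):\,|\lambda|>\tau}\frac{|\lambda|^2}{\tau^2}\le\mathbb E_\theta\big|\det(I-\tau^{-1}e^{i\theta}M)\big|^2 .$$

Next we need a norm on analytic functions that is both Hilbertian and submultiplicative. For a power series $F=\sum_{t\ge1}F_tz^t$ with possibly rectangular matrix coefficients, put
$$\|F\|^2=9\sum_{t\ge1}t^2\|F_t\|_{\rm HS}^2=9\,\mathbb E_\theta\|F'(e^{i\theta})\|_{\rm HS}^2 .$$
The series of a given shape and finite norm form a Hilbert space.

**Lemma 2.2.** *We have $\sup_{|z|\le1}\|F(z)\|_{\rm HS}\le\frac12\|F\|$ and $\|FG\|\le\|F\|\,\|G\|$.*

*Proof.* By Cauchy–Schwarz, $\sum_t\|F_t\|_{\rm HS}\le\frac{\pi}{3\sqrt6}\|F\|\le\frac12\|F\|$. Apply this bound to the undifferentiated factors in $(FG)'=F'G+FG'$. ∎

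In particular, if $F$ is square and $\|F\|<1$, then $I+F$ is invertible. Multiplication by $(I+F)^{-1}$, on either side, increases norms by a factor of at most $(1-\|F\|)^{-1}$.

For a smooth function of a complex variable $\zeta$, write $\partial=\partial/\partial\zeta$ and $\bar\partial=\partial/\partial\bar\zeta$. The operator $\partial\bar\partial$ is one quarter of the Laplacian, so a real function $f$ has $\partial\bar\partial f\ge0$ at a local minimum.

**Lemma 2.3.** *Let $g(\zeta)$ be holomorphic with values in a Hilbert space, and let $\dot g=\partial g$.*

- (a) *If $W=\|g\|^2+\eta$ with $\eta>0$, then $|\partial\log W|^2$ and $\partial\bar\partial\log W$ are both at most $\|\dot g\|^2/W$.*
- (b) *If $h=1-\|g\|^2>0$, then $|\partial\log h^{-2}|^2$ and $\partial\bar\partial\log h^{-2}$ are both at most $4\|\dot g\|^2/h^2$.*

*Proof.* We have $|\partial\|g\|^2|\le\|g\|\|\dot g\|$ and $\partial\bar\partial\|g\|^2=\|\dot g\|^2$. Both parts now follow from the identity $\partial\bar\partial\log f=\partial\bar\partial f/f-|\partial f|^2/f^2$. ∎

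## 3. Spectral radius bounds for random multipliers

*Proof of Theorem 1.7.* Put $V=V(A)$ and $t=\tau^{-2}=se^{-s}$. Let $A_S$ be the principal submatrix of $A$ on $S$. We have
$$\det(I-zAD)=\sum_{S\subseteq[n]}(-z)^{|S|}\det(A_S)\prod_{j\in S}d_j ,$$
and distinct monomials in the $d_j$ are orthogonal. By Fact 2.1 it suffices to prove
$$\sum_S t^{|S|}|\det A_S|^2\le\frac1{\det(I-sV)} .\tag{1}$$

By continuity we may assume $\rho(V)<1$. Then $p=(I-V)^{-1}\mathbf 1$ is positive and $Vp\le p$. Replacing $A_{jk}$ by $A_{jk}\sqrt{p_k/p_j}$ changes neither side of (1), so we may assume that the row sums of $V$ are at most $1$.

Hadamard's inequality, applied to the columns of $A_S$, gives
$$t^{|S|}|\det A_S|^2\le\sum_{f:S\to S}\ \prod_{k\in S}tV_{f(k),k}.$$
The graph of $f$ is a union of disjoint cycles, with a rooted tree attached at each vertex on a cycle. Give the edge from a parent $j$ to a child $k$ the weight $tV_{jk}$. Let $T_j^{(h)}$ be the total weight of the trees rooted at $j$ of height at most $h$. Then $T_j^{(0)}=1$, and by induction
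$$T_j^{(h+1)}\le\prod_k\big(1+tV_{jk}T_k^{(h)}\big)\le\exp(te^s)=e^s .$$
Summing out the trees therefore replaces $t$ by at most $te^s=s$ on the cycles. Write $V(\gamma)$ for the product of the entries of $V$ along a simple directed cycle $\gamma$. The left side of (1) is at most
$$\prod_\gamma\big(1+s^{|\gamma|}V(\gamma)\big)\le\exp\Big(\sum_{k\ge1}\frac{s^k\operatorname{tr}V^k}{k}\Big)=\frac1{\det(I-sV)} .$$

If $|A_{jk}|\le n^{-1/2}$, then $\operatorname{tr}V^k\le1$, so this is at most $1/(1-s)$. Taking $s=\frac12$ gives $\mathbb E\rho(AD)^2\le2\tau^2=4\sqrt e<7$. ∎

**Remark 3.1** (Random phases do not give Theorem 1.1). Let $m=\lfloor\frac12\log_3n\rfloor$. Let $A$ be block diagonal with $\lfloor n/m\rfloor$ blocks equal to $m^{-1/2}\mathbf 1\mathbf 1^\top\in\mathbb R^{m\times m}$, padded by zeros. Then $\sigma(A)=1$. Under independent uniform phases, a given block has all its phases within angle $\pi/3$ of $1$ with probability $3^{-m}\ge n^{-1/2}$. With probability tending to $1$ this happens in some block, and then $\rho(AD)\ge\sqrt m/2$.

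## 4. Perron roots along complex lines

Let $L$ be an index set of size $\ell\ge2$. Let $M(x)$ be an $L\times L$ matrix depending smoothly on $x$ in an open subset of $\mathbb C^L$, with zero diagonal and positive off-diagonal entries. It is irreducible, so its Perron root $R(x)$ is algebraically simple and depends smoothly on $x$.

Fix a point $x$, and let $p>0$ be the right Perron vector of $M=M(x)$. The matrix
$$P_{jk}=\frac{M_{jk}\,p_k}{R\,p_j}$$
is stochastic. Let $\pi$ be its stationary distribution, and put $\nu_{jk}=\pi_jP_{jk}$. Both marginals of $\nu$ equal $\pi$. We write $\|\cdot\|_\pi$ and $\|\cdot\|_\nu$ for the corresponding $\ell^2$ norms.

For a direction $y\in\mathbb C^L$ and $j\ne k$, define, at $\zeta=0$,
$$\varphi_{jk}(y)=\partial\log M_{jk}(x+\zeta y),\qquad \chi_{jk}(y)=\partial\bar\partial\log M_{jk}(x+\zeta y).$$
Note that $\varphi_{jk}$ is complex linear in $y$.

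The second derivative of a Perron root can be large when $P$ mixes slowly. The next proposition shows that slow mixing can be avoided by choosing the direction. It makes no assumption on the spectral gap of $P$.

**Proposition 4.1.** *Every complex subspace $\mathcal Y\subseteq\mathbb C^L$ of dimension greater than $2\ell/3$ contains a vector $y\ne0$ such that, at $\zeta=0$,*
$$\partial\bar\partial\log R(x+\zeta y)\le\sum_{j\ne k}\nu_{jk}\chi_{jk}(y)+9\,\|\varphi(y)\|_\nu^2 .$$

*Proof.* **Choice of direction.** Let $P^*$ be the adjoint of $P$ in $\ell^2(\pi)$. The self-adjoint operator $(P+P^*)/2$ has eigenvalues in $[-1,1]$. Its trace is zero, because $P$ has zero diagonal. If $f$ of its eigenvalues are at most $\frac12$, then $0\ge-f+(\ell-f)/2$, so $f\ge\ell/3$. Let $\mathcal F$ be the span of the corresponding eigenvectors. For $u\in\mathcal F$,
$$\mathcal E(u):=\sum_{j,k}\nu_{jk}|u_k-u_j|^2=2\operatorname{Re}\langle u,(I-P)u\rangle_\pi\ge\|u\|_\pi^2 .\tag{2}$$

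Put $\psi_j(y)=\sum_{k\ne j}P_{jk}\varphi_{jk}(y)$. Since $\dim\mathcal Y+\dim\mathcal F>\ell$, the $\ell$ linear equations
$$(I-P)u=\psi(y)\tag{3}$$
have a nonzero solution $(y,u)\in\mathcal Y\times\mathcal F$. If $y=0$, then (2) and (3) force $u=0$. Hence $y\ne0$.

By (2), (3) and $\|\psi\|_\pi\le\|\varphi\|_\nu$,
$$\mathcal E(u)\le2\|u\|_\pi\|\psi\|_\pi\le2\sqrt{\mathcal E(u)}\,\|\varphi\|_\nu .$$
Thus $\tilde\varphi_{jk}=\varphi_{jk}+u_k-u_j$ satisfies
$$\|\tilde\varphi\|_\nu\le3\|\varphi\|_\nu .\tag{4}$$

**The second derivative.** Define
$$P(\zeta)_{jk}=\frac{M_{jk}(x+\zeta y)\,p_k\,e^{2\operatorname{Re}(\zeta u_k)}}{R(x)\,p_j\,e^{2\operatorname{Re}(\zeta u_j)}} .$$
Its Perron root is $r(\zeta)=R(x+\zeta y)/R(x)$, and $P(0)=P$. At $\zeta=0$, for $j\ne k$,
$$\partial P_{jk}=P_{jk}\tilde\varphi_{jk},\qquad\partial\bar\partial P_{jk}=P_{jk}\big(\chi_{jk}+|\tilde\varphi_{jk}|^2\big).$$
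Equation (3) says exactly that $(\partial P)\mathbf 1=0$.

Let $q(\zeta)$ be the right Perron vector of $P(\zeta)$, normalized by $\pi^\top q(\zeta)=1$, so that $q(0)=\mathbf 1$. Differentiating $P(\zeta)q(\zeta)=r(\zeta)q(\zeta)$ at $0$ gives
$$(I-P)\,\partial q=-(\partial r)\mathbf 1 .$$
Multiplying by $\pi^\top$ gives $\partial r=0$. Then $\partial q$ is a constant vector with $\pi^\top\partial q=0$, so $\partial q=0$. Since $q$ is real, also $\bar\partial q=0$.

Now apply $\partial\bar\partial$ at $0$ to $r(\zeta)=\pi^\top P(\zeta)q(\zeta)$. Since $\pi^\top P\,\partial\bar\partial q=\pi^\top\partial\bar\partial q=0$, we obtain
$$\partial\bar\partial\log r=\partial\bar\partial r=\pi^\top(\partial\bar\partial P)\mathbf 1=\sum_{j\ne k}\nu_{jk}\chi_{jk}+\|\tilde\varphi\|_\nu^2 .$$
Together with (4), this proves the claim. ∎

## 5. Zerofreeness for well-chosen multipliers

Let $F$, $V$ and $\Omega$ be as in Theorem 1.3, and fix
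$$\delta=\frac1{400},\qquad\beta=\frac1{50}.$$

**The resolvent.** Let $U$ be the open set of all $x\in\mathbb C^n$ for which $\det(I-F(z)D(x))$ has no zero in $\overline{\mathbb D}$. For $x\in U$, put
$$G(x)=(I-FD(x))^{-1}F .$$
This function of $z$ is holomorphic near $\overline{\mathbb D}$ and vanishes at $0$. We write $G_{jk}$ for its blocks. We have
$$I-FD(x+y)=(I-FD(x))\,\big(I-G(x)D(y)\big).\tag{5}$$
For small $y$ it follows that $G(x+y)=\sum_{m\ge0}(G(x)D(y))^mG(x)$, and the series converges in norm by Lemma 2.2. Thus $G$ is holomorphic on $U$ as a Hilbert space valued function, and
$$\frac{\partial G_{jk}}{\partial x_l}=G_{jl}G_{lk}.\tag{6}$$

When $|x_j|\,\|G_{jj}\|<1$, define
$$N_j=(I+x_jG_{jj})^{-1},\qquad\Gamma_j=G_{jj}N_j .$$
The purpose of $\Gamma_j$ is to remove the dependence of $G_{jj}$ on $x_j$. The product rule gives
$$\frac{\partial\Gamma_j}{\partial x_l}=N_j\Big(\frac{\partial G_{jj}}{\partial x_l}-\mathbf 1_{l=j}\,G_{jj}^2\Big)N_j
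=\begin{cases}0,&l=j,\\ N_jG_{jl}G_{lj}N_j,&l\ne j.\end{cases}\tag{7}$$

**The potential.** Let $L\subseteq[n]$ be a nonempty set of coordinates that are still allowed to move. Define the open set
$$\mathcal O_L=\{x\in U:\ |x_j|<2,\ \|G_{jj}\|<2\delta,\ \|\Gamma_j\|<\delta\ \text{ for all }j\in L\}.$$
Let $\eta>0$ be a small number, to be fixed below. For $x\in\mathcal O_L$ and $j,k\in L$, put
$$W_{jk}=\|G_{jk}\|^2+\eta,\qquad h_k=1-\frac{\|\Gamma_k\|^2}{\delta^2},\qquad w_k=e^{-\beta|x_k|^2}h_k^{-2}.$$
Let $M$ be the $L\times L$ matrix with zero diagonal and with $M_{jk}=W_{jk}w_k$ for $j\neq k$. The potential is
$$R_L(x)=\rho(M).$$

The factor $e^{-\beta|x_k|^2}$ supplies negative curvature. The barrier $h_k^{-2}$ controls the diagonal blocks of $G$, which had to be left out of $M$ for Proposition 4.1 to apply.

**Lemma 5.1.** *Let $|L|\ge2$ and $x\in\mathcal O_L$. Suppose that $|x_j|\le1$ for $j\in L$ and that $R_L(x)\le\delta^2$. Then $x$ is not a local minimum of $R_L$ as a function of $(x_j)_{j\in L}$.*

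*Proof.* We use the notation of Section 4, with $\ell=|L|$ and $R=R_L(x)$. All indices range over $L$. Note that $w_k\ge e^{-\beta}$ and $h_k^{-2}\le e^\beta w_k$.

For $y\in\mathbb C^L$, let a dot denote the complex derivative in the direction $y$. Define two positive semidefinite Hermitian forms in $y$:
$$Q_1(y)=\sum_{j\ne k}\nu_{jk}\frac{\|\dot G_{jk}\|^2}{W_{jk}},\qquad Q_2(y)=\frac4{\delta^2}\sum_k\pi_k\frac{\|\dot\Gamma_k\|^2}{h_k^2}.$$
Let $Q=Q_1+Q_2$. We have
$$\log M_{jk}=\log W_{jk}+\log h_k^{-2}-\beta|x_k|^2 .$$
Apply Lemma 2.3(a) with $g=G_{jk}$ and Lemma 2.3(b) with $g=\Gamma_k/\delta$. Since $|x_k|\le1$, we get
$$\sum_{j\ne k}\nu_{jk}\chi_{jk}(y)\le Q(y)-\beta\|y\|_\pi^2,\qquad
\|\varphi(y)\|_\nu^2\le3Q(y)+3\beta^2\|y\|_\pi^2 .\tag{8}$$
We will show that $Q$ has small trace, by evaluating it on each coordinate vector $e_l$.

**The form $Q_1$.** For $y=e_l$, equation (6) and Lemma 2.2 give $\|\dot G_{jk}\|\le\|G_{jl}\|\,\|G_{lk}\|$. If $j,k,l$ are distinct, the definition of $P$ gives
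$$\nu_{jk}\frac{W_{jl}W_{lk}}{W_{jk}}=\frac R{w_l}\,\pi_jP_{jl}P_{lk}.$$
By stationarity, these terms sum over $j,k$ to at most $\pi_lR/w_l\le e^\beta\delta^2\pi_l$.

If $j=l$ or $k=l$, then $\|\dot G_{jk}\|^2/W_{jk}\le\|G_{ll}\|^2\le4\delta^2$. Such pairs have total $\nu$-mass $2\pi_l$. Therefore
$$Q_1(e_l)\le(e^\beta+8)\,\delta^2\pi_l\le10\,\delta^2\pi_l .$$

**The form $Q_2$.** For $y=e_l$, equation (7) gives $\dot\Gamma_l=0$. For $k\ne l$ it gives
$$\|\dot\Gamma_k\|^2\le(1-2\delta)^{-4}\,W_{kl}W_{lk}.$$
Moreover,
$$h_k^{-2}W_{kl}W_{lk}\le e^{2\beta}M_{kl}M_{lk}=e^{2\beta}R^2P_{kl}P_{lk}\le e^{2\beta}\delta^4P_{kl}.$$
Using stationarity again,
$$Q_2(e_l)\le4e^{2\beta}(1-2\delta)^{-4}\,\delta^2\pi_l\le5\,\delta^2\pi_l .$$

**Conclusion.** The vectors $e_l/\sqrt{\pi_l}$ form an orthonormal basis of $\ell^2(\pi)$. Hence the trace of $Q$ on this space is at most $15\delta^2\ell$, and fewer than $\ell/3$ of its eigenvalues exceed $45\delta^2$. So there is a complex subspace $\mathcal Y$ of dimension greater than $2\ell/3$ on which $Q(y)\le45\delta^2\|y\|_\pi^2$.

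By Proposition 4.1 and (8), some nonzero $y\in\mathcal Y$ satisfies, at $\zeta=0$,
$$\begin{aligned}
\partial\bar\partial\log R_L(x+\zeta y)&\le28\,Q(y)-(\beta-27\beta^2)\|y\|_\pi^2\\
&\le(0.007875-0.0092)\,\|y\|_\pi^2<0 .
\end{aligned}$$
This is impossible at a local minimum. ∎

Call a pair $(x,L)$ *admissible* if

- $x\in\mathcal O_L$ and $R_L(x)\le\delta^2$;
- $x_j\in\overline\Omega$ for $j\in L$, and $x_j\in\partial\Omega$ for $j\notin L$.

The next lemma shows that the bound on the potential prevents zeros from entering the disk.

**Lemma 5.2.** *Let $(x^0,L)$ be admissible with $|L|\ge2$. Let $\mathcal K$ be the set of all $x$ that agree with $x^0$ outside $L$ and for which $(x,L)$ is admissible. Then $\mathcal K$ is compact.*

*Proof.* The set $\mathcal K$ is bounded, so we only need to show that it is closed. For $x\in\mathcal K$ and distinct $j,k\in L$,
$$M_{jk}M_{kj}\le R_L(x)^2\le\delta^4,\qquad M_{kj}\ge\eta e^{-\beta}.$$
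Thus $M_{jk}=W_{jk}w_k$ is bounded uniformly on $\mathcal K$. Since $W_{jk}\ge\eta$ and $w_k\ge e^{-\beta}$, each of the two factors is uniformly bounded. In particular, every $h_k$ with $k\in L$ is bounded away from $0$.

Also, $G_{jj}=\Gamma_j+x_j\Gamma_jG_{jj}$ gives $\|G_{jj}\|\le\delta/(1-\delta)$. So the whole submatrix $G_{LL}$ has uniformly bounded norm on $\mathcal K$.

If $y$ is supported on $L$, then $\det(I-GD(y))=\det(I-G_{LL}D(y)_{LL})$. By (5) and Lemma 2.2, there is therefore $r>0$ with the following property: $x+y\in U$ whenever $x\in\mathcal K$ and $y$ is supported on $L$ with $\|y\|_\infty<r$.

Consequently every limit point $x$ of $\mathcal K$ lies in $U$. By continuity, it satisfies $\|G_{jj}\|\le\delta/(1-\delta)<2\delta$ and $h_j>0$ for all $j\in L$. Thus $x\in\mathcal O_L$. The remaining conditions pass to the limit, so $x\in\mathcal K$. ∎

*Proof of Theorem 1.3.* **Initial point.** At $x=0$ we have $G=F$ and $\Gamma_j=F_{jj}$, and $\|F_{jk}\|^2=9V_{jk}$. Also
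$$9V_{jj}\le9\rho(V)\le0.36\,\delta^2 .$$
Hence $0\in\mathcal O_{[n]}$ and $h_j\ge0.64$ for every $j$. By monotonicity of the Perron root,
$$R_{[n]}(0)\le0.64^{-2}\,\rho\big(9V+\eta\mathbf 1\mathbf 1^\top\big).$$
Since $0.36/0.64^2<1$, we can fix $\eta>0$ so small that $(0,[n])$ is admissible.

**Freezing a coordinate.** Suppose that $(x^0,L)$ is admissible and $|L|\ge2$. By Lemma 5.2, $R_L$ attains its minimum on $\mathcal K$ at some point $x$.

Suppose that $x_j\in\Omega$ for every $j\in L$. Both $\Omega$ and $\mathcal O_L$ are open. So any nearby point that agrees with $x$ outside $L$ and has a smaller value of $R_L$ would also belong to $\mathcal K$. Thus $x$ would be a local minimum, contrary to Lemma 5.1.

Therefore $x_j\in\partial\Omega$ for some $j\in L$. Deleting $j$ from $L$ replaces $M$ by a principal submatrix, which does not increase the Perron root. Hence $(x,L\setminus\{j\})$ is admissible.

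**The last coordinate.** After $n-1$ steps we have an admissible pair $(x,\{j\})$. Choose any $d_j\in\partial\Omega$, and let $d_k=x_k$ for $k\ne j$. For $|z|\le1$, Lemma 2.2 gives
$$\|(d_j-x_j)G_{jj}(z)\|_{\rm HS}\le2\cdot\tfrac12\cdot2\delta<1 .$$
By (5), $d\in U$. ∎

*Proof of Theorem 1.1.* We prove a block version. Let $A$ be partitioned into blocks, let $\sigma^2$ be the Perron root of the matrix $(\|A_{jk}\|_{\rm HS}^2)$, and let $\Omega$ be as in Theorem 1.3.

For $a>\sigma$, apply Theorem 1.3 to $F(z)=zA/(2000a)$. This gives $d\in(\partial\Omega)^n$ with $\rho(AD(d))<2000a$. Let $a\downarrow\sigma$. By compactness of $(\partial\Omega)^n$ and continuity of $\rho$,
$$\min_{d\in(\partial\Omega)^n}\rho(AD(d))\le2000\,\sigma .\tag{9}$$
Theorem 1.1 is the case where $\Omega=\mathbb D$ and all blocks have size one. ∎

*Proof of Corollary 1.4.* We may discard zero summands. Take thin singular value decompositions $A_j=X_j\Sigma_jY_j^*$, and form the block rows
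$$X=(X_j\Sigma_j^{1/2})_j,\qquad Y=(Y_j\Sigma_j^{1/2})_j .$$
Then $\sum_jd_jA_j=XD(d)Y^*$ has the same nonzero eigenvalues as $Y^*XD(d)$. The $(j,k)$ block of $Y^*X$ has squared Hilbert–Schmidt norm
$$\operatorname{tr}\big(Y_j\Sigma_jY_j^*\,X_k\Sigma_kX_k^*\big)=T_{jk}.$$
The bound now follows from (9).

If $\sum_j|A_j|\preceq I$, then the $k$-th column sum of $T$ is at most $\operatorname{tr}|A_k^*|=\operatorname{tr}|A_k|\le\varepsilon$.

In the rank-one case, write $A_j=u_jv_j^*$ with $\|u_j\|=\|v_j\|$. Then $T_{jk}=|v_j^*u_k|^2$. This matrix has the same nonzero eigenvalues as
$$\sum_j(u_j\otimes\bar u_j)(v_j\otimes\bar v_j)^*=\sum_jA_j\otimes\overline{A_j}.\qquad∎$$

## 6. On the choice of multipliers

*Proof of Theorem 1.6.* **(b) implies (a).** Rescale so that $\max_{w\in K}|w|=1$. The component $\Omega$ of $\mathbb C\setminus K$ containing $0$ is open and bounded. It is contained in $\mathbb D$, and $\partial\Omega\subseteq K$. By (9), statement (a) holds. Before rescaling, the constant is $C_K=2000\max_{w\in K}|w|$.

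**(a) implies (b).** Consider the positive definite $n\times n$ matrices
$$A_n=I+n^{-1/2}\,\mathbf 1\mathbf 1^\top .$$
Each row has squared norm $2+2n^{-1/2}\le4$, so $\sigma(A_n)\le2$. Let $D=\operatorname{diag}(d_j)$, and let $\mu_n$ be the empirical distribution of the $d_j$. For $|z|\max_j|d_j|<1$, the matrix determinant lemma gives
$$\det(I-zA_nD)=\big(1-\sqrt n\,f_n(z)\big)\prod_j(1-zd_j),\qquad f_n(z)=\int\frac{zw}{1-zw}\,d\mu_n(w).\tag{10}$$

By (a), for each $n$ we can choose $d_j\in K$ with $\rho(A_nD)\le2C_K$. Then $f_n-n^{-1/2}$ has no zeros in some disk about $0$ that does not depend on $n$.

Along a subsequence, $\mu_n$ converges weakly to a probability measure $\mu$ on $K$. On that disk, $f_n-n^{-1/2}$ then converges locally uniformly to
$$f(z)=\sum_{k\ge1}z^k\int w^k\,d\mu(w).$$
Since $f(0)=0$, Hurwitz's theorem forces $f\equiv0$. Hence $\int w\,g(w)\,d\mu(w)=0$ for every polynomial $g$.

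Suppose that $0$ lies in the unbounded component of $\mathbb C\setminus K$. By Runge's theorem, $1/w$ is then a uniform limit of polynomials on $K$. This gives $\int1\,d\mu=0$, a contradiction.

**Real signs.** Let $d_j\in\{\pm1\}$ and $S=\sum_jd_j$. Since $zd_j/(1-zd_j)=(zd_j+z^2)/(1-z^2)$,
$$1-\sqrt n\,f_n(z)=\frac{1-n^{-1/2}Sz-(1+\sqrt n)z^2}{1-z^2}.$$
The product of the two roots of the numerator has modulus $(1+\sqrt n)^{-1}$. So one root satisfies $|z|\le(1+\sqrt n)^{-1/2}<1$. By (10), it is a zero of $\det(I-zA_nD)$. Therefore
$$\rho(A_nD)\ge(1+\sqrt n)^{1/2}>n^{1/4}.\qquad∎$$
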